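\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathcal G}
\newcommand{\HC}{\mathcal H}
\newcommand{\fl}{\mathfrak l}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}

\title[Traces of symplectic derivations and homology cylinders]{Traces of symplectic derivations\\ and cycles on the group of homology cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

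\begin{document}

\begin{abstract}
Morita used the traces of symplectic derivations to define characteristic classes of the homology cobordism group $\HC_{g,1}$ of homology cylinders. He conjectured that those of degree two give rise to homomorphisms on the homology cobordism group of homology $3$--spheres. We disprove this conjecture by showing that every class which involves a trace vanishes. The identity behind the proof also produces new cycles: the abelianization of $\HC_{g,1}$ has infinite rank for every $g\geq 2$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{M93}, Morita found an infinite dimensional abelian quotient of the Lie algebra $\fl_g^+$ of symplectic derivations of a free Lie algebra, given by his trace maps. Such quotients are a source of cohomology classes, and one would like to know which classes arise from them. See \cite{M08a} for this question in the case of the moduli spaces of curves. The simplest classes made from the traces are $t_{2k+1}\in H^2(\fl_g^+)^{\Sp}$, $k\geq1$. Under Kontsevich's theorem \cite{Ko} they correspond to the Morita classes in $H_{4k}(\mathrm{Out}\,F_{2k+2};\Q)$ \cite{M99}. Kupers, Miller and Patzt \cite{KMP} recently proved that these are all non-zero.

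The group which corresponds to $\fl_g$ in low dimensional topology is the homology cobordism group $\HC_{g,1}$ of homology cylinders, introduced by Garoufalidis and Levine \cite{GL}. It contains the mapping class group, and its center contains the group $\Theta^3$ of homology $3$--spheres modulo smooth homology cobordism. In \cite{M06,M08b}, Morita lifted his classes to $\HC_{g,1}$. He conjectured that the lift of $t_{2k+1}$ is non-zero on $\HC_{g,1}/\Theta^3$ and zero on $\HC_{g,1}$. Each Morita class would then yield a non-trivial homomorphism $\Theta^3\to\Q$. The theorem of \cite{KMP} is a necessary first step in this program.

In this paper, we settle the conjecture, and the answer is negative: the lifted classes vanish on both groups. More generally, we show that Morita's construction gives nothing on $\HC_{g,1}$ beyond extensions of the Mumford--Morita--Miller classes. The reason is arithmetic and cannot be seen in the rational Lie algebra. We prove that the value of a lifted class on an integral cycle is divisible by almost every prime.

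The same method shows that $\HC_{g,1}$ has a large amount of rational homology of a different origin. We construct infinitely many independent homomorphisms from $\HC_{g,1}$ to the $p$--adic integers, for every $g\geq2$ and every prime $p$.

\section{Homology cylinders and their characteristic classes}

Let $\Sigma_{g,1}$ be a compact oriented surface of genus $g\geq1$ with one boundary component. Its fundamental group $\pi$ is free on $\gamma_1,\dots,\gamma_{2g}$, and the boundary represents
$$\zeta=[\gamma_1,\gamma_2]\cdots[\gamma_{2g-1},\gamma_{2g}],\qquad [a,b]=aba^{-1}b^{-1}.$$
Put $H=H_1(\Sigma_{g,1};\Z)$ and $H_\Q=H\otimes\Q$. Let $\fl_g(d)$ be the space of derivations of degree $d$ of the free Lie algebra on $H_\Q$ which kill the symplectic class, and let $\fl_g^+=\bigoplus_{d\geq1}\fl_g(d)$. The trace $\fl_g(d)\to S^dH_\Q$ is the abelianized trace of the matrix of Fox derivatives of a derivation. By \cite{M93}, the traces of odd degree and the isomorphism $\fl_g(1)\cong\Lambda^3H_\Q$ define a homomorphism from $\fl_g^+$ to the abelian Lie algebra
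$$A=\Lambda^3H_\Q\oplus\bigoplus_{k\geq1}S^{2k+1}H_\Q .$$

\begin{definition}
A \emph{homology cylinder} is a compact oriented $3$--manifold with boundary identified with $\partial(\Sigma_{g,1}\times[0,1])$, such that both inclusions of $\Sigma_{g,1}$ are isomorphisms on integral homology. Under stacking, their smooth homology cobordism classes form a group $\HC_{g,1}$. We put $\overline{\HC}_{g,1}=\HC_{g,1}/\Theta^3$, and write $\HC^{\rm top}_{g,1}$ for the group defined by topological homology cobordism.
\end{definition}

Let $\pi=\Gamma_1\supset\Gamma_2\supset\cdots$ be the lower central series. Let $\G=\G_g$ be the group of continuous automorphisms of $\varprojlim\pi/\Gamma_d$ which fix $\zeta$, and let $\G[d]$ be the kernel of its action on $\pi/\Gamma_{d+1}$. Then $\G/\G[1]=\Sp(2g,\Z)$, and the Johnson homomorphism identifies $\G[d]/\G[d+1]$ with a lattice in $\fl_g(d)$. The cohomology of $\G$ always means that of the discrete group.

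\begin{theorem}[Garoufalidis--Levine \cite{GL}]\label{th:GL}
Stallings' theorem defines homomorphisms
$$\HC_{g,1}\longrightarrow\overline{\HC}_{g,1}\longrightarrow\HC_{g,1}^{\rm top}\longrightarrow\G,$$
and $\HC_{g,1}\to\G/\G[d]$ is surjective for every $d$.
\end{theorem}

We describe the lift of the traces to $\G$ by means of the Magnus representation; compare \cite{M93,MS}. Let $\Z[[H]]$ be the completion of $\Z H$ at its augmentation ideal $I$. For $\phi\in\G$, put
$$J_\phi=\det\bigl(\partial\phi(\gamma_i)/\partial\gamma_j\bigr)\in\Z[[H]].$$
This element has augmentation $1$, and $J_{\phi\phi'}=J_\phi\,\phi(J_{\phi'})$. The linear map $\mu_n\colon\Z H\to S^nH$, $[v]\mapsto v^n$, kills $I^{n+1}$ and sends $([v_1]-1)\cdots([v_n]-1)$ to $n!\,v_1\cdots v_n$. Hence
$$\Tr_n(\phi)=\frac1{n!}\,\mu_n(\log J_\phi)\in S^nH_\Q$$
is a crossed homomorphism. On $\G[n]$ it is the trace of the Johnson homomorphism. The following lemma shows that it agrees with the lift used in \cite{M06,M08b}.

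\begin{lemma}\label{lem:unique}
Two crossed homomorphisms $\G\to S^{2k+1}H_\Q$ which agree on $\G[2k+1]$ are cohomologous. So are two crossed homomorphisms $\G\to\Lambda^3H_\Q$ which agree on $\G[1]$.
\end{lemma}

\begin{proof}
For $1\leq d\leq2k$, the highest weight of $S^{2k+1}H_\Q$ occurs in $H_\Q^{\otimes(d+2)}$ only if $d=2k-1$. In that case the weight vector is a power of a single vector, which does not lie in $\fl_g(d)$. Thus in both statements the difference vanishes on $\G[1]$ and comes from $\Sp(2g,\Z)$. It is a coboundary because the central element $-1$ acts by $-1$.
\end{proof}

The first Johnson homomorphism also extends to a crossed homomorphism $\tau_0\colon\G\to\Lambda^3H_\Q$. We recall a construction in Section 4. Taking cup products of $\tau_0,\Tr_3,\Tr_5,\dots$ and applying invariant forms, we obtain Morita's homomorphism
$$\rho^*\colon H^*(A)^{\Sp}=(\Lambda^*A^*)^{\Sp}\longrightarrow H^*(\G;\Q),$$
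where $A^*$ is the graded dual. The invariant skew form on $S^{2k+1}H_\Q$ gives the class $t_{2k+1}\in H^2(\fl_g^+)^{\Sp}$, and its image under $\rho^*$ is denoted by
$$\tilde t_{2k+1}\in H^2(\G;\Q).$$

\section{Main results}

The following conjecture is stated in \cite[Section 11]{M06}.

\begin{conjecture}[Morita]\label{conj}
For every $k\geq1$ and large $g$, the pullback of $\tilde t_{2k+1}$ is
\begin{enumerate}
\item[(i)] non-zero in $H^2(\overline{\HC}_{g,1};\Q)$, and
\item[(ii)] zero in $H^2(\HC_{g,1};\Q)$.
\end{enumerate}
\end{conjecture}

The two parts together say that $\tilde t_{2k+1}$ is the non-zero transgression of a homomorphism $\Theta^3\to\Q$. Our first theorem shows that (i) is false and (ii) is true.

\begin{theorem}\label{th:A}
For all $g\geq1$ and $k\geq1$, we have $\tilde t_{2k+1}=0$ in $H^2(\G;\Q)$. Hence this class vanishes on $\HC_{g,1}$, $\overline{\HC}_{g,1}$ and $\HC^{\rm top}_{g,1}$.

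More generally, $\rho^*$ kills every invariant form which has positive degree in $\bigoplus_{k\geq1}S^{2k+1}H_\Q$. Its image is generated by classes $\tilde e_i\in H^{2i}(\G;\Q)$, $i\geq1$, where $\tilde e_i$ is the contraction of $\tau_0^{2i}$ along any connected trivalent graph.
\end{theorem}

On the mapping class group, $\tilde e_i$ is a non-zero multiple of the $i$-th Mumford--Morita--Miller class \cite{KM}.

In the same place, Morita asked for the abelianization of $\HC_{g,1}$, and whether $H_2(\HC_{g,1};\Z)$ has rank one. Cha, Friedl and Kim \cite{CFK} found a quotient $(\Z/2)^\infty$ of $\HC_{g,1}$. They obtained abelian quotients of infinite rank for surfaces with at least two boundary components. For one boundary component, Massuyeau and Sakasai \cite{MS} proved that $H_1(\HC_{g,1};\Q)\neq0$ for large $g$. Their proof uses an invariant abelian quotient of $\fl_g^+$ of weight $12$, whose existence was established by computer (see \cite{MSS}). We prove the following.

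\begin{theorem}\label{th:B}
Let $g\geq2$. Then $H_j(\HC_{g,1};\Q)$ is infinite dimensional for $1\leq j\leq g/2$. In particular, the abelianization of $\HC_{g,1}$ has infinite rank. Moreover, every finite abelian group is a quotient of $\HC_{g,1}$. The same statements hold for $\overline{\HC}_{g,1}$ and $\HC_{g,1}^{\rm top}$.
\end{theorem}

\section{Proof of the vanishing theorem}

We first prove that a certain cup product, which depends on two characters $z$ and $x$ of $\pi$, does not change when $x$ is replaced by $xz$. We then combine this with a Frobenius congruence.

Fix a prime $p$. Let $\Pi$ be the pro-$p$ completion of $\pi$, on which $\G$ acts, and let $H_p=H\otimes\Z_p$. The letter $R$ denotes a commutative noetherian complete local $\Z_p$--algebra with residue field $\mathbb F_p$. By a \emph{representation} we mean a continuous homomorphism $r\colon\Pi\to\mathrm{GL}_n(R)$ which is upper unitriangular modulo the maximal ideal. Its values on the generators may be chosen freely among such matrices. A \emph{character} is a representation with $n=1$.

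Let $Z(r)$ be the module of continuous crossed homomorphisms $\Pi\to R^n$. Evaluation on the generators identifies it with $R^{2gn}$. In these coordinates, let $J_\phi(r)$ be the determinant of
$$\phi^*\colon Z(r)\longrightarrow Z(r\phi),\qquad y\longmapsto y\phi=y\circ\phi .$$
It is a power series in the entries of the matrices $r(\gamma_i)-1$, and
\begin{equation}\label{eq:J}
J_{\phi\phi'}(r)=J_\phi(r)\,J_{\phi'}(r\phi).
\end{equation}
For a character $z$, it is the value at $z$ of the element $J_\phi$ of Section 2. For a triangular representation, it is the product of the values at the diagonal characters.

Let $\nabla$ be the derivation $[v]\mapsto[v]\otimes v$, and put
$$\kappa_\phi=J_\phi^{-1}\nabla J_\phi\in\Z[[H]]\otimes H,\qquad \kappa^{(i)}_\phi=(\mu_i\otimes1)(\kappa_\phi)\in S^iH\otimes H .$$
These are crossed homomorphisms. Note that $\kappa^{(i)}$ is integral and equals $(i+1)!\Tr_{i+1}$, where $v^{i+1}$ is identified with $v^i\otimes v$. For $u\in Z(1)=\mathrm{Hom}(H,R)$ and $\epsilon^2=0$, we have
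\begin{equation}\label{eq:dJ}
J_\phi\bigl(z(1+\epsilon u)\bigr)=J_\phi(z)\bigl(1+\epsilon\,u(\kappa_\phi(z))\bigr).
\end{equation}

We use the following coefficient modules. The ring $\Lambda_2=\Z_p[[H_p\oplus H_p]]$ is the ring of functions of a pair of characters $(z,x)$. A \emph{tensor} is a multilinear map among the modules $R$, $Z(1)$, $Z(z)$ and $Z(z^{-1})$ whose matrix coefficients belong to $\Lambda_2$. The group $\G$ acts on tensors from the left. To evaluate $\phi F$, compose the characters and the inputs with $\phi$, apply $F$, and compose the output with $\phi^{-1}$ if it is a function on $\Pi$. Composition and contraction of tensors are equivariant, so they induce products in the cohomology of $\G$.

Next we give a version with twisted coefficients of Kawazumi's construction \cite{Ka} of the extended Johnson homomorphism. Our convention is $\delta f(\gamma,\gamma')=f(\gamma)+\gamma f(\gamma')-f(\gamma\gamma')$. Let $\alpha,\beta$ be characters, $a\in Z(\alpha)$ and $b\in Z(\beta)$, so that $(a\cup b)(\gamma,\gamma')=a(\gamma)\beta(\gamma)b(\gamma')$. There is a unique continuous $1$--cochain $m(a,b)$ with coefficients in $\alpha\beta$ which vanishes on the generators and satisfies
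$$\delta m(a,b)=-a\cup b .$$
Indeed, it is the corner entry of a triangular $3\times3$ representation. Put
$$(\phi m)(a,b)=m(a\phi,b\phi)\phi^{-1},\qquad \tau_\phi=m-\phi m .$$
Since $\phi m$ satisfies the same equation as $m$, we have $\tau_\phi(a,b)\in Z(\alpha\beta)$. Thus $\tau$ is a crossed homomorphism on $\G$ with values in bilinear maps.

From now on, $u\in Z(1)$, $a\in Z(z)$ and $b\in Z(z^{-1})$. Define
$$\langle a,b\rangle=m(a,b)(\zeta).$$
Elements of $Z(1)$ vanish on $\zeta$, and $\phi(\zeta)=\zeta$, so this pairing is $\G$--invariant. For $z=1$ it is the usual symplectic pairing, by which we identify $H^*$ with $H$. Since $R$ is local, the pairing is unimodular for every $z$. Dual bases $a_l,b_l$ therefore give an invariant tensor
$$\Omega=\sum_l a_l\otimes b_l\in Z(z)\otimes Z(z^{-1}).$$
The pointwise product $ab$ satisfies $\delta(ab)=-a\cup b-b\cup a$. Hence
\begin{equation}\label{eq:shuffle}
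m(a,b)+m(b,a)-ab\in Z(1).
\end{equation}

\begin{lemma}\label{lem:tau}
The following equalities hold in the cohomology of $\G$ with coefficients in tensors.
\begin{enumerate}
\item[(i)] $\langle\tau(u,a),b\rangle+\langle u,\tau(a,b)\rangle=0$ in $H^1$.
\item[(ii)] $\tau(\tau(u,a),b)+\tau(u,\tau(a,b))=0$ in $H^2$.
\item[(iii)] $\langle u,\tau(\Omega)\rangle=-u(\kappa(z))$ in $H^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The corner entry of a triangular $4\times4$ representation gives a unique $1$--cochain $m_3(u,a,b)$ which vanishes on the generators and satisfies
$$\delta m_3=-m(u,a)\cup b-u\cup m(a,b).$$
Write $f\circ\tau_\phi$ for $f(\tau_\phi(u,a),b)+f(u,\tau_\phi(a,b))$. The cochains $m_3-\phi m_3$ and $(\phi m)\circ\tau_\phi$ on $\Pi$ have the same coboundary. Therefore
$$\sigma_\phi=m_3-\phi m_3-(\phi m)\circ\tau_\phi$$
is a tensor with values in $Z(1)$. Evaluating this equation at $\zeta$ gives (i). We also have
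$$\sigma_\phi+\phi\sigma_{\phi'}-\sigma_{\phi\phi'}=(\phi\phi'm-\phi m)\circ\tau_\phi=-(\phi\tau_{\phi'})\circ\tau_\phi,$$
which gives (ii).

The element of $Z(z(1+\epsilon u))$ with the same coordinates as $a$ is $a+\epsilon\,m(u,a)$. Its composition with $\phi$ is
$$a\phi+\epsilon\,m(u\phi,a\phi)+\epsilon\,\tau_\phi(u,a)\phi .$$
So the matrix of $\phi^*$ at $z(1+\epsilon u)$ is its matrix at $z$ multiplied by $1+\epsilon\,\tau_\phi(u,\cdot)$. By \eqref{eq:dJ},
$$u(\kappa_\phi(z))=\tr\tau_\phi(u,\cdot)=\sum_l\langle\tau_\phi(u,a_l),b_l\rangle .$$
Now (iii) follows by contracting (i) with $\Omega$.
\end{proof}

For $z=1$, these constructions make sense over $\Z$. By (i) and \eqref{eq:shuffle}, the class of $\langle u,\tau(a,b)\rangle$ in $H^1(\G;H^{\otimes3})$ is cyclically symmetric and is skew in $a,b$. Over $\Z[1/6]$, it is therefore represented by its antisymmetrization, which we call $\tau_0$. On $\G[1]$ this is the first Johnson homomorphism, up to normalization. By (iii), the contraction of $\tau_0$ to $H_\Q$ is cohomologous to $\pm\kappa^{(0)}$.

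The next proposition is the key to both theorems.

\begin{proposition}\label{prop:psi}
There are tensors $\psi_\phi(a,b)$ with values in $R$, depending on $z$ and $x$, such that
\begin{equation}\label{eq:psi}
(\psi_{\phi\phi'}-\psi_\phi-\phi\psi_{\phi'})(a,b)=\tau_\phi(a,b)\bigl((\phi\kappa_{\phi'})(xz)-(\phi\kappa_{\phi'})(x)\bigr).
\end{equation}
\end{proposition}

\begin{proof}
For $c\in Z(1)$, put $h=m(a,b)+c$. The formula
$$r(z,x,a,b,c)=\begin{pmatrix}1+st\,h&s\,a\\ t\,b&1+st\,(ab-h)\end{pmatrix}\begin{pmatrix}xz&0\\0&x\end{pmatrix}$$
defines a representation over $R[s,t]/(s^2,t^2)$. It becomes triangular when $s=0$ or $t=0$. Hence we can define $\psi_\phi$ by
$$J_\phi\bigl(r(z,x,a,b,0)\bigr)=J_\phi(xz)J_\phi(x)\bigl(1+st\,\psi_\phi(a,b)\bigr).$$
For $c=0$, the entries of the matrices of the generators are polynomials in $s\,a(\gamma_i)$ and $t\,b(\gamma_i)$. So $\psi_\phi$ is bilinear, with coefficients in $\Lambda_2$.

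Passing from $0$ to $c$ multiplies the representation by $\mathrm{diag}(1+stc,1-stc)$. The resulting change of $J_\phi$ can be computed modulo $(s,t)$, and \eqref{eq:dJ} gives
$$J_\phi\bigl(r(z,x,a,b,c)\bigr)=J_\phi(xz)J_\phi(x)\Bigl(1+st\,\psi_\phi(a,b)+st\,c\bigl(\kappa_\phi(xz)-\kappa_\phi(x)\bigr)\Bigr).$$
By the definition of $\tau$,
$$r(z,x,a,b,0)\,\phi=r\bigl(z\phi,x\phi,a\phi,b\phi,\tau_\phi(a,b)\phi\bigr).$$
The coefficient of $st$ in \eqref{eq:J} is now \eqref{eq:psi}.
\end{proof}

For $v,w\in H$, we write $v\cdot w$ for the intersection number, and $\tau_0(v,w)$ for the contraction of $\tau_0$ with $v\wedge w$.

\begin{corollary}\label{cor:shear}
Let $p\geq5$. Then
\begin{align*}
\kappa(z)\cdot\kappa(xz)&=\kappa(z)\cdot\kappa(x)&&\text{in }H^2(\G;\Lambda_2),\\
\tau_0\bigl(\kappa(z),\kappa(xz)\bigr)&=\tau_0\bigl(\kappa(z),\kappa(x)\bigr)&&\text{in }H^3(\G;\Lambda_2\otimes H).
\end{align*}
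\end{corollary}

\begin{proof}
By \eqref{eq:psi}, the class $\tau(a,b)\bigl(\kappa(xz)-\kappa(x)\bigr)$ is zero. Contracting with $\Omega$ and using Lemma~\ref{lem:tau}(iii), we get the first equality.

For the second, substitute the class $\tau(u,a)$ for $a$ and use Lemma~\ref{lem:tau}(ii). This gives
$$\tau(u,\tau(a,b))\bigl(\kappa(xz)-\kappa(x)\bigr)=0 .$$
Contract with $\Omega$ as before. The outer $\tau$ involves only trivial characters, so it may be replaced by $\tau_0$.
\end{proof}

We now regard $\Lambda=\Z_p[[H_p]]$ and $\Lambda_2$ as the rings of $\Z_p$--valued measures on $H_p$ and $H_p\times H_p$. The function $z(v)x(w)$ is the Dirac measure at $(v,w)$. Thus replacing $x$ by $xz$ is the push-forward along $(v,w)\mapsto(v+w,w)$. Also, $\nabla$ is multiplication by the function $v$, and $\mu_i$ is integration of $v^i$. For $i\geq0$ and $j\geq1$, define a continuous $\mathrm{GL}(H_p)$--equivariant function with values in $S^iH_p\otimes S^jH_p$ by
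$$\Phi(v,w)=\begin{cases}(v/p)^i\otimes w^j&(v\in pH_p),\\ 0&(\text{otherwise}).\end{cases}$$

\begin{lemma}\label{lem:dwork}
Let $p\geq5$, $f,f'\in\Lambda^\times$, $\eta=f^{-1}\nabla f$ and $\eta'=f'^{-1}\nabla f'$. Let $D$ be the $\Lambda^2H_p$--valued measure $\eta(dv)\wedge\eta'(dw)$. Then, modulo $p$,
$$\int\Phi(v,w)\,dD\equiv\int v^i\otimes w^j\,dD,\qquad \int\Phi(v+w,w)\,dD\equiv0 .$$
\end{lemma}

\begin{proof}
We use the argument of the Dieudonn\'e--Dwork lemma. Let $F$ be the endomorphism $[v]\mapsto[pv]$ of $\Lambda$. Since $f^p\equiv Ff$ modulo $p$, the element $\nu=p^{-1}\log(f^p/Ff)$ belongs to $\Lambda$. As $\nabla F=p(F\otimes1)\nabla$, we obtain
\begin{equation}\label{eq:dwork}
\eta=v\,\nu+(F\otimes1)\eta .
\end{equation}
The second term is supported on $pH_p$, and there the first term is divisible by $p$. So the restriction of $\eta$ to $pH_p$ is congruent to $(F\otimes1)\eta$. This gives the first congruence.

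By \eqref{eq:dwork} for $\eta$ and $\eta'$, the measure $D$ is the sum of $(v\wedge w)\,\nu(dv)\nu'(dw)$ and a measure supported where $v\in pH_p$ or $w\in pH_p$. The second integral is taken over the set where $v+w\in pH_p$. On this set, $v\wedge w=(v+w)\wedge w$ is divisible by $p$. On its intersection with the support of the other summand we have $w\in pH_p$, so $w^j$ is divisible by $p$.
\end{proof}

\begin{proposition}\label{prop:vanish}
For $i\geq0$ and $j\geq1$, we have
\begin{align*}
\kappa^{(i)}\cdot\kappa^{(j)}&=0&&\text{in }H^2(\G;S^iH_\Q\otimes S^jH_\Q),\\
\tau_0\bigl(\kappa^{(i)},\kappa^{(j)}\bigr)&=0&&\text{in }H^3(\G;S^iH_\Q\otimes S^jH_\Q\otimes H_\Q).
\end{align*}
\end{proposition}

\begin{proof}
Let $\omega$ be either of the two cocycles. It takes values in a $\G$--module $V$ which is free of finite rank over $\Z[1/6]$, and it does not depend on $p$.

Let $p\geq5$ and integrate $\Phi$ against the difference of the two sides in Corollary~\ref{cor:shear}. The result is a coboundary with values in $V\otimes\Z_p$. Every value of $\kappa$, and every translate of such a value by $\G$, is a logarithmic derivative. Moreover, both cocycles are obtained from $\kappa(z)\wedge\kappa(x)$. By Lemma~\ref{lem:dwork}, the coboundary is congruent to $\pm\omega$ modulo $p$.

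Consequently, the value of $\omega$ on any cycle with coefficients in the dual of $V$ is an element of $\Z[1/6]$ divisible by all primes $p\geq5$. It is zero. Over $\Q$, cohomology is dual to homology with dual coefficients, so the class of $\omega$ vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:A}]
The class $\tilde t_{2k+1}$ is a multiple of the complete contraction of $\kappa^{(2k)}\cdot\kappa^{(2k)}$. It vanishes by Proposition~\ref{prop:vanish}.

By Weyl's invariant theory, the image of $\rho^*$ is spanned by contractions along graphs. Each vertex is either a trivalent vertex labelled by $\tau_0$, or a \emph{trace vertex} of valence $2k+1\geq3$ labelled by $\kappa^{(2k)}$. The class of a graph vanishes if the graph contains one of the following:
\begin{enumerate}
\item[(a)] an edge with both ends at trace vertices;
\item[(b)] a $\tau_0$--vertex two of whose edges end at trace vertices.
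\end{enumerate}
If the two trace vertices are distinct, this is Proposition~\ref{prop:vanish}. If they coincide, a skew tensor is contracted with a symmetric one. A $\tau_0$--vertex with a loop represents $\pm\kappa^{(0)}$. By the case $i=0$ of the proposition, it may take the place of one of the two trace vertices in (a) or (b).

By Lemma~\ref{lem:tau}(ii) with $z=1$ and the skew symmetry of $\tau_0$, a Whitehead move on an edge between two distinct $\tau_0$--vertices changes the class at most by a sign.

Suppose that a graph has a trace vertex and does not contain (a). Delete the trace vertices, and take a component $B$ of what remains which was attached to one of them. It is a connected trivalent graph with at least one leg. If $B$ has two or more legs, shorten a path between two of them by Whitehead moves until it has a single vertex. This produces (b). If $B$ has just one leg, it contains a cycle. Shorten the cycle to a loop, and then shorten a path from the leg to this loop. This produces (a) or (b) with one factor $\kappa^{(0)}$. Hence the class of the graph is zero.

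Finally, any two connected trivalent graphs with the same number of vertices are related by Whitehead moves. So the remaining graphs give products of the classes $\tilde e_i$.
\end{proof}

\begin{remark}
The counterpart of Corollary~\ref{cor:shear} for $\fl_g^+$ is the $\mathrm{GL}(2,\Z)$--symmetry of graphs of rank two. It was used in \cite{CHKV} to show that certain assembled classes vanish. Polynomial test functions cannot detect any consequence of it for $t_{2k+1}$, because $(v\cdot w)^{2k}$ is itself invariant. The new point here is the use of the locally polynomial function $\Phi$, together with \eqref{eq:dwork}.
\end{remark}

\section{Cycles on the group of homology cylinders}

In this section, we prove Theorem~\ref{th:B} by summing \eqref{eq:psi} over characters of finite order. The construction is suggested by the rank two part of the abelianization of $\fl_g^+$, found by Conant, Kassabov and Vogtmann \cite{CKV}. That part has no $\Sp$--invariants, but its analogue for finite abelian covers does.

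Let $q>2$ be a power of $p$. For $n\geq2$, let $X_n$ be the set of characters of $H$ of order exactly $q^n$, with values in $\Z_p[\mu_{q^n}]$. In a sum over $x\in X_n$, we always put $z=x^{q^{n-1}}$. The map $x\mapsto xz$ is a permutation of $X_n$ which does not change $z$. Therefore
\begin{equation}\label{eq:perm}
\sum_{x\in X_n}f(z)f'(xz)=\sum_{x\in X_n}f(z)f'(x)
\end{equation}
for any functions $f,f'$. Define
$$\varepsilon_n(\phi)=\sum_{x\in X_n}\psi_\phi(\Omega)(z,x).$$

\begin{proposition}\label{prop:hom}
The map $\varepsilon_n\colon\G\to\Z_p$ is a homomorphism. It is continuous for the topology defined by the subgroups $\G[d]$.
\end{proposition}

\begin{proof}
The sum is Galois invariant, so it lies in $\Z_p$. Contract \eqref{eq:psi} with $\Omega$ and sum over $X_n$. The right hand side gives zero by \eqref{eq:perm}. Since $\G$ permutes $X_n$, the left hand side gives $\varepsilon_n(\phi\phi')-\varepsilon_n(\phi)-\varepsilon_n(\phi')$. Modulo a power of $p$, the value $\varepsilon_n(\phi)$ depends only on the compositions of $\phi$ with finitely many homomorphisms from $\pi$ to finite $p$--groups. This proves continuity.
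\end{proof}

To evaluate $\varepsilon_n$, we use the equivariant intersection form of Papakyriakopoulos and Turaev (see \cite{Tu}). We prove the few facts that we need. Let $g\geq2$, let $P\subset\pi$ be generated by $\gamma_1,\dots,\gamma_4$, and put $\zeta'=[\gamma_1,\gamma_2][\gamma_3,\gamma_4]$. Let $H'$ be the abelianization of $P$. Let $K=[P,P]$, with lower central series $K=K_1\supset K_2\supset\cdots$. We regard $\G_2$ as a subgroup of $\G_g$ fixing the other generators.

\begin{lemma}\label{lem:beta}
For every $v\in P$, there is a crossed homomorphism $\beta_v\colon P\to\Z P$ with $\beta_v(\zeta')=v-1$.
\end{lemma}

\begin{proof}
The values at $\zeta'$ of crossed homomorphisms form the right ideal generated by the Fox derivatives of $\zeta'$. The elements $v$ for which $v-1$ lies in this ideal form a subgroup of $P$. The derivatives of $[a,b]$ are $1-aba^{-1}$ and $a(1-ba^{-1}b^{-1})$. So the subgroup contains the conjugates of $\gamma_1$ and $\gamma_2$ by $\gamma_1\gamma_2$, and hence $\gamma_1$ and $\gamma_2$. In the same way it contains the conjugates of $\gamma_3$ and $\gamma_4$ by $[\gamma_1,\gamma_2]$. Thus it is all of $P$.
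\end{proof}

Fix such a $\beta_v$ for each $v$. For $v_0=[\gamma_1,\gamma_2]$, we take $\beta_{v_0}(\gamma_i)$ to be $\gamma_i-1$ for $i=1,2$ and $0$ for $i=3,4$. Extend each $\beta_v$ to $\pi$ by zero on the other generators, so that $\beta_v(\zeta)=v-1$. For $v,v'\in K$, let $\lambda(v',v)\in\Z H'$ be the image of $\beta_v(v')$.

\begin{lemma}\label{lem:lambda}
For $v,v'\in K$ and any character $z$, we have
$$\sum_l a_l(v)\,b_l(v')=\lambda(v',v)(z^{-1})=-\lambda(v,v')(z).$$
\end{lemma}

\begin{proof}
Put $b_v=z^{-1}\circ\beta_v\in Z(z^{-1})$. For $a\in Z(z)$, apply the representation $\left(\begin{smallmatrix}1&az^{-1}\\0&z^{-1}\end{smallmatrix}\right)$ to $\beta_v$. The second column is a crossed homomorphism. Its lower entry is $b_v$, and its upper entry differs from $m(a,b_v)$ by an element of $Z(1)$. Evaluation at $\zeta$ gives $\langle a,b_v\rangle=a(v)$. Hence $b_v=\sum_l a_l(v)b_l$, which is the first equality.

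Now take $a=z\circ\beta_{v'}$. Then $\langle a,b_v\rangle=\lambda(v,v')(z)$, and symmetrically $\langle b_v,a\rangle=\lambda(v',v)(z^{-1})$. By \eqref{eq:shuffle}, their sum is $a(\zeta)b_v(\zeta)=0$.
\end{proof}

\begin{proposition}\label{prop:value}
Let $v_1,\dots,v_4\in K$, and put $s_{ij}=\lambda(v_i,v_j)+\lambda(v_j,v_i)$. There is an element $\phi\in\G_2$ such that, for all $n\geq2$,
$$\varepsilon_n(\phi)=\sum_{x\in X_n}\bigl(s_{13}(z)s_{24}(x)+s_{24}(z)s_{13}(x)-s_{14}(z)s_{23}(x)-s_{23}(z)s_{14}(x)\bigr).$$
\end{proposition}

\begin{proof}
\textbf{Construction of $\phi$.} Define elements of $K_3$ by
$$n_1=[v_2,[v_3,v_4]],\quad n_2=[v_1,[v_4,v_3]],\quad n_3=[v_4,[v_1,v_2]],\quad n_4=[v_3,[v_2,v_1]].$$
The abelian group $K_3/K_5$ is a $P$--module by conjugation, and $\theta=\sum_j\beta_{v_j}n_j$ is a crossed homomorphism $P\to K_3/K_5$. By the Jacobi identity in $K_4/K_5$,
$$\theta(\zeta')=\sum_j[v_j,n_j]=[[v_1,v_2],[v_3,v_4]]+[[v_3,v_4],[v_1,v_2]]=0 .$$
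So there is an endomorphism $\phi_0$ of $P$ with $\phi_0(\gamma)\equiv\theta(\gamma)\gamma$ and $\phi_0(\zeta')\equiv\zeta'$ modulo $K_5$.

Put $N_0=K_4$ and $N_{d+1}=[P,N_d]$. Then $K_5\subset N_1$. By the three subgroups lemma, $K$ acts trivially on $N_d/N_{d+2}$, so this group is an $H'$--module. Suppose that $\phi_d\equiv\phi_0$ modulo $K_4$ and that $\phi_d(\zeta')\in N_{d+1}\zeta'$. Write
$$\phi_d(\zeta')\zeta'^{-1}=\sum_i(\gamma_i-1)y_i\quad\text{in }N_d/N_{d+2}.$$
Multiply the images of the generators on the left by lifts of the values of the crossed homomorphism $-\sum_i\beta_{\gamma_i}y_i$. Since $\phi_d$ is the identity on $H'$, the new endomorphism $\phi_{d+1}$ satisfies $\phi_{d+1}(\zeta')\in N_{d+2}\zeta'$. As $N_d\subset\Gamma_{d+1}P$, the sequence $\phi_d$ converges to an element $\phi\in\G_2$. It satisfies $\phi(\gamma_i)\equiv\theta(\gamma_i)\gamma_i$ modulo the closure of $K_4$.

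\smallskip
\textbf{Computation of $\psi_\phi$.} Let $r=r(z,x,a,b,0)$ and $\mathfrak n=(s,t)$, so that $\mathfrak n^2=(st)$ and $\mathfrak n^3=0$. We have $r\equiv1$ modulo $\mathfrak n^d$ on $K_d$. For $y\in Z(r)$, $v\in K$ and $v'\in K_d$, it follows that
\begin{equation}\label{eq:comm}
y([v,v'])\equiv(r(v)-1)\,y(v')-(r(v')-1)\,y(v)\pmod{\mathfrak n^{d+1}}.
\end{equation}
Thus $y$ vanishes on $K_4$, and on $K_3$ it is a $P$--equivariant homomorphism with values divisible by $st$. Hence $r\phi=r$ and
$$\phi^*y=y+\sum_j(r\circ\beta_{v_j})\,y(n_j).$$
Taking the determinant, we find
$$J_\phi(r)=1+\sum_j\tr r\bigl(\beta_{v_j}(n_j)\bigr)=1+st\,\psi_\phi(a,b).$$

Consider the term $j=1$. Put $\lambda_i=\lambda(v_i,v_1)$ and
$$Y_i=\begin{pmatrix}0&s\,a(v_i)\\ t\,b(v_i)&0\end{pmatrix},\qquad B_i=\begin{pmatrix}\lambda_i(xz)&0\\0&\lambda_i(x)\end{pmatrix}.$$
By \eqref{eq:comm},
$$r\bigl(\beta_{v_1}(n_1)\bigr)=Y_2Y_3B_4-Y_2Y_4B_3-(Y_3Y_4-Y_4Y_3)B_2 .$$
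After contraction with $\Omega$, the entries of $Y_iY_j$ depend only on $z$. By \eqref{eq:perm}, we may therefore replace $B_i$ by the scalar $\lambda_i(x)$ in the sum over $X_n$. The last term then has trace zero. By Lemma~\ref{lem:lambda}, the contraction of $\tr(Y_iY_j)$ is $-st\,s_{ij}(z)$. So the contribution of $j=1$ to $\varepsilon_n(\phi)$ is
$$\sum_{x\in X_n}\bigl(s_{24}(z)\,\lambda(v_3,v_1)(x)-s_{23}(z)\,\lambda(v_4,v_1)(x)\bigr).$$
The other three contributions are obtained by the permutations $(12)(34)$, $(13)(24)$ and $(14)(23)$. Their total is the stated formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:B}]
The map $\lambda(\cdot,v_0)\colon K\to\Z H'$ is an equivariant homomorphism. Its image is an ideal $\mathfrak j$, which contains
$$\lambda([\gamma_1,\gamma_3],v_0)=(1-\gamma_3)(\gamma_1-1).$$
Also $\lambda(v_0,v_0)=0$. Given $f_1,f_3\in\mathfrak j$, apply Proposition~\ref{prop:value} with $v_2=v_4=v_0$ and $\lambda(v_i,v_0)=f_i$ for $i=1,3$. Write $f^-(x)=f(x)-f(x^{-1})$. By Lemma~\ref{lem:lambda}, we obtain $\phi\in\G_2$ with
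\begin{equation}\label{eq:value}
\varepsilon_l(\phi)=-\sum_{x\in X_l}\bigl(f_1^-(x)f_3^-(z)+f_3^-(x)f_1^-(z)\bigr)\qquad(l\geq2).
\end{equation}

Fix $N$, and let $2\leq n\leq N$. Let $\chi$ be the character of $H'$ sending every generator to one primitive $q^n$-th root of unity. Put $\chi'=\chi^{q^{n-1}}$ and $\xi=\chi'(\gamma_1)$. The algebra $\Q[H'/q^NH']$ is a product of fields, one for each Galois orbit of characters. The element $(1-\gamma_3)(\gamma_1-1)$ is non-zero at $\chi$ and at $\chi'$. So we can choose $f_1,f_3\in\mathfrak j$ and an integer $c>0$ such that
$$f_1(\chi)=f_3(\chi')=c\,\xi,$$
and such that, among the characters of $H'/q^NH'$, the element $f_1$ vanishes outside the orbit of $\chi$ and $f_3$ vanishes outside the orbit of $\chi'$. Call the resulting automorphism $\phi_n$.

Let $2\leq l\leq N$. In \eqref{eq:value}, we always have $f_1^-(z)=0$, because $z$ has order $q$. If $f_3^-(z)\neq0$, then $x|_{H'}$ has order $q^l$. Thus $\varepsilon_l(\phi_n)=0$ for $l\neq n$. For $l=n$, we get a non-empty sum of Galois conjugates of $-c^2(\xi-\xi^{-1})^2$. This number is totally positive, since $q>2$. Hence the matrix $(\varepsilon_l(\phi_n))_{2\leq l,n\leq N}$ is non-singular.

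By Theorem~\ref{th:GL} in genus $2$ and Proposition~\ref{prop:hom}, the matrix remains non-singular when the $\phi_n$ are replaced by suitable homology cylinders $M_n\in\HC_{2,1}$. Since $N$ is arbitrary, the image $W$ of $H_1(\HC_{2,1};\Q)$ in $H_1(\HC_{g,1};\Q)$ is infinite dimensional.

The closure of the image of $(\varepsilon_2,\dots,\varepsilon_N)$ on $\HC_{g,1}$ is a free $\Z_p$--module of rank $N-1$. So $\HC_{g,1}$ surjects onto $(\Z/p^e)^{N-1}$ for all $p$, $e$ and $N$, and therefore onto every finite abelian group.

If $2j\leq g$, choose $j$ disjoint copies of $\Sigma_{2,1}$ in $\Sigma_{g,1}$. They define a homomorphism $(\HC_{2,1})^j\to\HC_{g,1}$. Its restrictions to the factors are conjugate by mapping classes, so each has image $W$ in first homology. Taking one element from each factor gives the class of a $j$--torus. The images of these classes under
$$H_j(\HC_{g,1};\Q)\longrightarrow\Lambda^jH_1(\HC_{g,1};\Q)$$
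span $\Lambda^jW$, which is infinite dimensional.

All the $\varepsilon_n$ are defined on $\G$, so the same proof applies to $\overline{\HC}_{g,1}$ and $\HC_{g,1}^{\rm top}$.
\end{proof}

\section{Further results}

The Morita classes do give secondary invariants, although not on $\Theta^3$. Let $\HC_{g,1}[d]$ denote the inverse image of $\G[d]$. We use the theorem of \cite{KMP} (see also \cite{GVW}) in the following form: for each $k\geq1$, the class $t_{2k+1}\in H^2(\fl_g^+)$ is non-zero for all large $g$. This theorem was not used above.

\begin{corollary}
Let $k\geq1$, and let $g$ be large with respect to $k$. There is a homomorphism
$$\hat t_{2k+1}\colon\HC_{g,1}[2k+2]\longrightarrow\Q$$
which is invariant under conjugation by $\HC_{g,1}$ and depends only on the image in $\G$, and which is non-zero on $\HC_{g,1}[d]$ for every $d\geq2k+2$.
\end{corollary}

\begin{proof}
By Theorem~\ref{th:A}, there is a function $\hat t_{2k+1}$ on $\G$ whose coboundary is the contraction of $\Tr_{2k+1}\cup\Tr_{2k+1}$. This cocycle vanishes whenever one of its arguments lies in $\G[2k+2]$. So the restriction of $\hat t_{2k+1}$ to $\G[2k+2]$ is a conjugation invariant homomorphism.

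Suppose that it vanishes on $\HC_{g,1}[d]$. Then the pullback of the function to $\HC_{g,1}$ descends to $\G/\G[d]$, by Theorem~\ref{th:GL}. Thus the cocycle is a coboundary on the torsion-free nilpotent group $\G[1]/\G[d]$. A symplectic expansion \cite{Ma} identifies the Mal'cev Lie algebra of this group with $\fl_g^+/\bigoplus_{i\geq d}\fl_g(i)$. The map induced by $\Tr_{2k+1}$ is the trace in degree $2k+1$ and is zero in higher degrees. It is zero in lower degrees by the proof of Lemma~\ref{lem:unique}. By Nomizu's theorem \cite{No}, the cocycle defining $t_{2k+1}$ is then a coboundary on this Lie algebra, and hence on $\fl_g^+$. This is a contradiction.
\end{proof}

\begin{remark}
For $g=1$, the intersection form on the commutator subgroup of $\pi$ vanishes, so the construction of Section 5 gives no information. We do not know whether $H_1(\HC_{1,1};\Q)$ is infinite dimensional. Non-abelian finite covers may be useful in this case.
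\end{remark}

\begin{problem}
Determine all continuous homomorphisms $\G\to\Z_p$. In particular, decide whether further ones are obtained when the sums over $X_n$ are replaced by modular symbols of $p$--power level.
\end{problem}

\end{document}
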